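\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\ddc}{dd^c}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title{Ancient K\"ahler-Ricci flows and negative valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sun and Zhang conjectured that non-collapsed ancient K\"ahler-Ricci flows, compact or not, are characterized by a degeneration to a K\"ahler-Ricci shrinker together with a K\"ahler class. We treat shrinkers with arbitrary klt singularities, subject to a regularity condition that all smooth shrinkers satisfy. We
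\begin{itemize}
\item construct a complete non-collapsed ancient flow for every such degeneration and every relatively ample real class;
\item prove that these data determine the flow uniquely, with no assumption on curvature, completeness or the rate of convergence;
\item deduce existence and uniqueness of Ricci-flat K\"ahler metrics with a prescribed asymptotic cone with H\"older potential.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

An ancient K\"ahler-Ricci flow is a family of K\"ahler metrics $\omega(t)$, $t\in(-\infty,0]$, on a complex $n$-manifold $X$ such that
$$\partial_t\omega=-\mathrm{Ric}(\omega).$$
It is \emph{non-collapsed} if Perelman's $\mu$-functional is bounded below. Smooth blow-up limits of finite time singularities are flows of this kind. So are K\"ahler-Ricci shrinkers and Ricci-flat K\"ahler metrics with Euclidean volume growth.

Sun and Zhang \cite[Section 6.5]{SZ} proposed that such flows are characterized by three pieces of data. The first is a polarized Fano fibration $(S,\xi)$ carrying a shrinker. The second is a weak Fano fibration $X\to Y$ with a negative valuation degenerating it to $(S,\xi)$. The third is a K\"ahler class on $X$. Our main goal is to show that these data give rise to exactly one flow.

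\begin{theorem}\label{t:main}
Let $\pi:X\to Y$ be a non-collapsing weak Fano fibration with $X$ smooth. Let $d$ be a negative valuation degenerating it to a polarized Fano fibration $(S,\xi)$, and let $\omega_S$ be a tame K\"ahler-Ricci shrinker on $(S,\xi)$. Then for every $\pi$-ample $\mathbb R$-divisor $A$ there is a unique ancient K\"ahler-Ricci flow on $X$ with $[\omega(0)]=2\pi c_1(A)$ which is asymptotic to $(d,\omega_S)$.

This flow is complete, and $\mu(g(t),\tau)\ge-C$ for all $t\le0$ and $\tau>0$. Its blow-downs converge to the self-similar flow of $\omega_S$, smoothly on $S^{\rm reg}$ and at a polynomial rate at the level of potentials.
\end{theorem}

The terms are defined in Section \ref{s:setup}. \emph{Asymptotic} means that the rescaled potentials converge, and no rate is required. \emph{Tame} means that the scalar curvature is non-negative, and that the self-similar potential is H\"older continuous up to the singular time, where it is proper. The variety $S$ may be non-compact, need not be asymptotically conical, and may have any klt singularities, including singularities that extend to infinity.

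Here are two special cases.

\begin{corollary}\label{c:CY}
In Theorem \ref{t:main}, suppose that $\omega_S$ is a Ricci-flat K\"ahler cone metric with locally H\"older continuous potential. Then each class $2\pi c_1(A)$ contains a unique Ricci-flat K\"ahler metric asymptotic to $(d,\omega_S)$. It is complete and has Euclidean volume growth.
\end{corollary}

\begin{corollary}\label{c:Hilb}
Every projective crepant resolution of a tame shrinker carries a complete non-collapsed ancient flow in each relatively ample class. This applies to the Hilbert scheme of $k$ points on any K\"ahler-Ricci shrinker surface.
\end{corollary}

The static case has a long history. For cones with smooth link, Corollary \ref{c:CY} goes back to Kronheimer, Tian--Yau and Joyce, and the general theory is due to Conlon--Hein \cite{CH}. Particular cones with singular link were treated in \cite{Joyce,YangLi,CR,Sz1}, by gluing in known models along the singular rays. Uniqueness was studied by Sz\'ekelyhidi \cite{Sz2}. For flows, Deruelle--Ozuch \cite{DO} constructed four-dimensional ancient solutions coming out of orbifolds by gluing, and Y.~Li \cite{YuLi} parametrized ancient flows whose tangent flow is smooth and compact. Singular tangent flows of K\"ahler-Ricci flows are polarized Fano fibrations by Hallgren--Zhang \cite{HZ}.

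Our proof needs no model near the singular set. We first transplant the potential of the shrinker to $X$ by an explicit formula that preserves plurisubharmonicity. This gives exact solutions on large parabolic cylinders with polynomially small error. A decay estimate for differences of solutions then yields both existence and uniqueness. The decay estimate follows the scheme of \cite{Sz2,CS}, which combines a Liouville theorem on the singular limit with a non-concentration estimate.

Theorem \ref{t:main} is one direction of the picture in \cite{SZ}. We do not prove that every non-collapsed ancient flow is asymptotic to such data. We also take the shrinker as given; its existence on a K-polystable $(S,\xi)$ is \cite[Conjecture 1.2]{SZ}.

\section{Set-up}\label{s:setup}

We write $\ddc=\sqrt{-1}\partial\bar\partial$, $\Delta=\tr_\omega\ddc$ and $\square=\partial_t-\Delta$. Hermitian metrics on $\mathbb R$-line bundles are written additively and called weights, so the logarithm of a volume form is a weight on the canonical bundle. The positive constants $c,C,\gamma$ may change from line to line. They do not depend on the large scale parameters.

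\subsection{Negative valuations}
We follow \cite{SZ}. The fibration $\pi:X\to Y$ is projective, $Y$ is normal and affine, and $L=-K_X$ is $\pi$-nef and $\pi$-big. Let $\mathfrak R=\bigoplus_kH^0(X,kL)$. The map $\iota:X\to Z=\operatorname{Proj}\mathfrak R$ is a crepant resolution. A negative valuation $d$ on $\mathfrak R$ degenerates $X$ to $(S,\xi)$ if its graded ring is the anticanonical ring of $S$, and the reversed grading is induced by $\xi$. Let $D_\lambda$, $\lambda>0$, be the corresponding group of dilations of $S$, lifted canonically to $-K_S$.

The Rees construction gives a flat family
$$\mathcal Z\subset\C^{N_1}_x\times\mathbb P^{N_2}\times\C^r_\sigma\longrightarrow\C^r_\sigma$$
with fiber $S$ over $0$ and $Z$ over $(1,\dots,1)$. It is projective over the flat family $\mathcal Y\subset\C^{N_1}\times\C^r$ of affine bases. The dilations extend to $\mathcal Z$, with $x_i\mapsto\lambda^{a_i}x_i$ and $\sigma_j\mapsto\lambda^{c_j}\sigma_j$, where $a_i,c_j>0$. All fibers are normal. We have $\mathcal O(1)=-mK_{\mathcal Z/\C^r}$ for some $m$, since this holds over the torus and the divisors $\{\sigma_j=0\}$ are prime and principal. Put
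$$Z_\lambda=D_\lambda^{-1}Z,\qquad \iota_\lambda=D_\lambda^{-1}\circ\iota:X\to Z_\lambda .$$
Thus $Z_\lambda$ lies over a point with $|\sigma|\le C\lambda^{-\gamma}$.

Define the radius $\varrho$ by $\sum_i\varrho^{-2a_i}|x_i|^2=1$, with $\varrho=0$ where $x=0$. Then $D_\lambda^*\varrho=\lambda\varrho$. On $X$, $S$ or $Z_\lambda$ we use the cylinders
$$P_k=\{\varrho\le k\}\times[-k,0].$$
Let $\ell=\log(1+|x|^2)$. Let $\varphi_0$ be the sum of $\ell$ and the Fubini--Study weight on $-K_{\mathcal Z/\C^r}$, and put $\chi=\ddc\varphi_0$ and $\Omega=e^{-\varphi_0}$.

\subsection{Tame shrinkers}
A shrinker on $(S,\xi)$ is a $\xi$-invariant, locally bounded, psh weight $\varphi_S$ on $-K_S$ such that $\omega_S=\ddc\varphi_S$ is a K\"ahler metric on $S^{\rm reg}$ and
$$\omega_S^n=e^{f-\varphi_S},\qquad f=\mathcal L\varphi_S,\qquad \mathcal L=\partial_\lambda|_{\lambda=1}D_\lambda^* .$$
Its self-similar potential is $\Psi(t)=|t|(D^*_{1/|t|}\varphi_S+n-n\log|t|)$. It satisfies
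\begin{equation}\label{e:self}
\partial_t\Psi=\log(\ddc\Psi)^n,\qquad \Psi(t)=\lambda^{-1}D_\lambda^*\Psi(\lambda t)-nt\log\lambda .
\end{equation}
We call a family $U(t)$ of weights on $tK$ \emph{H\"older} if $U(t)-|t|\varphi_0$ is locally H\"older continuous in space and time, for the ambient distance.

\begin{definition}[Tame shrinker]
The shrinker is tame if its scalar curvature is non-negative, $\Psi$ is H\"older on $S\times[-1,0]$, and $\Psi(0)>0$ on $\{\varrho>0\}$.
\end{definition}

Examples are given in Section \ref{s:ex}. For a tame shrinker, homogeneity gives
\begin{equation}\label{e:gap}
c\varrho-C|t|\le\Psi(t)-D_{1/2}^*\Psi(t)\le C(\varrho+|t|).
\end{equation}
Since $\Psi$ is psh and $\xi$-invariant, $D_\lambda^*\Psi$ is convex in $\log\lambda$. Hence $f$ is locally bounded and $f\ge c\varrho-C$. Since $\partial_t^2\Psi=-R\le0$, we have $\partial_t\Psi\le\log\Omega+C$ on each $P_k$.

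The psh function $\Psi(0)$ descends to the affine base, and it is locally H\"older there. Indeed, let $F_y$ denote the fibers of a proper algebraic surjection. Then
$$\inf_{y_0}\big(\mathrm{dist}(F_y,F_{y_0})+\mathrm{dist}(F_{y'},F_{y_0})\big)$$
is semialgebraic, and it tends to $0$ locally uniformly with $|y-y'|$. So it is $O(|y-y'|^\gamma)$.

\subsection{Asymptotic flows}
Fix a smooth projective compactification $\bar X$ with normal crossing boundary, on which $\iota$ extends to a morphism to $\mathbb P^{N_1}\times\mathbb P^{N_2}$ and $A$ extends to an ample $\mathbb R$-divisor. Let $h$ be a smooth weight on this extension such that $\ddc h=2\bar\omega$ is K\"ahler.

Extend $\Psi$ to a H\"older family on $\mathcal Z\times(-\infty,0]$ satisfying the second identity in \eqref{e:self}. To obtain one, take any H\"older extension and average its rescalings with a partition of unity in $\log(\varrho+|t|+\sum|\sigma_j|^{1/c_j})$. The \emph{model} on $X$ is
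$$\Psi_X(t)=h+\iota^*\Psi(t).$$
Other choices change it by $O(\lambda^{1-\gamma})$ on $P_\lambda$.

A \emph{solution} is a smooth family of weights $\varphi(t)$ on $A-tL$ with
$$\omega=\ddc\varphi>0,\qquad\partial_t\varphi=\log\omega^n .$$

\begin{definition}[Asymptotic flow]
An ancient flow is asymptotic to $(d,\omega_S)$ if it is given by a solution with $\sup_{P_\lambda}|\varphi-\Psi_X|=o(\lambda)$ as $\lambda\to\infty$.
\end{definition}

The \emph{rescaling} of $\varphi$ by $\lambda$ is
$$u(t)=\lambda^{-1}(\varphi(\lambda t)-h)-nt\log\lambda .$$
When we work with $u$, all objects on $\mathcal Z$ are pulled back by $\iota_\lambda$. The rescaled metric is $\ddc u+2\lambda^{-1}\bar\omega$. The rescaling of $\Psi_X$ is $\Psi|_{Z_\lambda}$.

A \emph{subsolution} is a family of psh weights with $\partial_t\Theta\le\log(\ddc\Theta)^n$ in the viscosity sense, continuous except for finitely many downward jumps in time. It suffices to check the inequality off a proper analytic subset. Maxima and convex combinations of subsolutions are subsolutions. We will often use the inequality
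\begin{equation}\label{e:AM}
\log\omega^n-n+\tr_\omega\alpha\ge\log\alpha^n\qquad(\alpha\ge0).
\end{equation}

\section{Existence and uniqueness of ancient flows}

In this section we prove Theorem \ref{t:main} assuming three propositions. They are proved in Sections \ref{s:local} and \ref{s:linear}.

\begin{proposition}\label{p:local}
There is $\beta_0<1$ such that for all large $\lambda$ there is a solution $\varphi^\lambda$ on $P_\lambda$ with
$$|\varphi^\lambda-\Psi_X|\le\lambda^{\beta_0},\qquad\log\tr_\omega\bar\omega\le\lambda^{\beta_0}.$$
This holds uniformly for the shrinkers $g^*\varphi_S$, with $g$ in a compact subset of $\Aut(S,\xi)$.
\end{proposition}

\begin{proposition}\label{p:compact}
Let $\lambda_i\to\infty$. Let $\varphi_i,\varphi_i'$ be solutions whose rescalings by $\lambda_i$ converge to $\Psi$ uniformly on every $P_k$. Then the rescaled metrics converge smoothly on compact subsets of $S^{\rm reg}\times(-\infty,0)$.

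Let $p_i$ be pluriharmonic and $\delta_i>0$. Suppose that $w_i=\delta_i^{-1}(\varphi_i-\varphi_i'-p_i)$, in the rescaled coordinates, is uniformly bounded on each $P_k$ for large $i$. Then a subsequence converges on $S^{\rm reg}\times(-\infty,0)$ to a solution of $\square w=0$. If $w=0$, then $\sup_{P_1}|w_i|\to0$.
\end{proposition}

A function $H$ on $S$ has \emph{exponent} $a$ if $D_\lambda^*H=\lambda^aH$.

\begin{proposition}\label{p:liouville}
Let $\square w=0$ on $S^{\rm reg}\times(-\infty,0)$, and suppose that $|w|\le Ck(1+\log k)$ on $P_k$ for all $k\ge1$. Then
$$w=\re H+\partial_r|_{r=0}\,g_r^*\Psi .$$
Here $H$ is a sum of regular functions of exponent at most $1$, and $g_r$ is a one-parameter subgroup of $\Aut(S,\xi)$ for which $g_r^*\Psi$ is convex in $r$. If $|w|\le Ck^\beta$ with $\beta<1$, then $w=\re H$ and the exponents in $H$ are at most $\beta$.
\end{proposition}

\subsection{A decay estimate}
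Lift a homogeneous basis of the regular functions on $S$ to functions $H_j$ on $X$, and let $b_j$ be the exponents. Viewed on $Z_\lambda$, the function $\lambda^{-b_j}H_j$ converges to the given function on $S$ at a polynomial rate. Let $\mathcal P$ be the space of real parts of linear combinations of the $H_j$ with $b_j<1$. Define $\mathcal P'$ in the same way with $b_j\le1$. Both spaces are finite dimensional. If $b$ is the largest exponent below $1$, then for large $\lambda$ and $k\ge1$,
\begin{equation}\label{e:poly}
\sup_{P_{k\lambda}}|p|\le Ck^b\sup_{P_\lambda}|p|\qquad(p\in\mathcal P).
\end{equation}
The same holds on $\mathcal P'$ with $1$ in place of $b$. Put
$$E_\lambda(w)=\inf_{p\in\mathcal P}\sup_{P_\lambda}|w-p| .$$
In the iterations below, all scales are powers of $2$.

\begin{lemma}\label{l:decay}
For each $\beta\in(b,1)$ there are $K,\lambda_0,\epsilon_0>0$ with the following property. If $\lambda\ge\lambda_0$, and $\varphi,\varphi'$ are solutions on $P_{K\lambda}$ with $E_{K\lambda}(\varphi-\Psi_X)$ and $E_{K\lambda}(\varphi'-\Psi_X)$ at most $\epsilon_0\lambda$, then
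$$E_\lambda(\varphi-\varphi')\le\tfrac12\max_{2\le k\le K}k^{-\beta}E_{k\lambda}(\varphi-\varphi').$$
\end{lemma}

\begin{proof}
Take counterexamples with $K,\lambda_i\to\infty$ and $\epsilon_0\to0$. After subtracting elements of $\mathcal P$, both rescaled solutions converge to $\Psi$. Let $\delta_i=E_{\lambda_i}(\varphi_i-\varphi_i')$, attained by $p_i$.

The minimizers at the scales $k\lambda_i$ and $2k\lambda_i$ differ by at most $C\delta_ik^\beta$ on $P_{k\lambda_i}$. Summing these differences, using \eqref{e:poly} and $b<\beta$, gives $|w_i|\le Ck^\beta$ on $P_k$. By Proposition \ref{p:liouville} the limit is $\re H$, with exponents below $1$. So we can change $p_i$ within $\mathcal P$ to make the limit zero. Proposition \ref{p:compact} then gives $\sup_{P_1}|w_i|\to0$, which contradicts the definition of $\delta_i$.
\end{proof}

\subsection{Existence and completeness}
Fix $\beta\in(\max\{b,\beta_0\},1)$. We claim that there is $\lambda_1$ such that
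$$E_\lambda(\varphi^\Lambda-\Psi_X)\le\lambda^\beta\qquad(\lambda_1\le\lambda\le\Lambda).$$
For $\lambda\ge\Lambda/K$ this follows from Proposition \ref{p:local}. For smaller $\lambda$ we use downward induction. Lemma \ref{l:decay}, applied to $\varphi^\Lambda$ and $\varphi^{K\lambda}$, bounds the left side by $\frac12\lambda^\beta+2(K\lambda)^{\beta_0}$. This is at most $\lambda^\beta$ once $\lambda_1$ is large.

Sum the differences of the minimizers as above, and subtract an element of $\mathcal P$ from $\varphi^\Lambda$. We obtain
\begin{equation}\label{e:C0}
\sup_{P_\lambda}|\varphi^\Lambda-\Psi_X|\le C\lambda^\beta\qquad(\lambda_1\le\lambda\le\Lambda).
\end{equation}

To estimate the metric of $\varphi=\varphi^\Lambda$, consider the function
$$G=\varphi(t)-\tfrac12\varphi(2t)-\tfrac12h .$$
By \eqref{e:AM}, \eqref{e:gap} and \eqref{e:C0},
\begin{equation}\label{e:G}
\square G\ge\tr_\omega\bar\omega-n\log2,\qquad c\varrho-C(1+|t|)\le G\le C(1+\varrho+|t|).
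\end{equation}
Fix $\lambda\ge\lambda_1$, and put $\ell_\lambda=\iota_\lambda^*\ell$ and $e=\lambda\Delta\ell_\lambda$. The parabolic Schwarz lemma gives $\square\log e\le Ce/\lambda$. Hence, for suitable uniform constants $C_1,C_2$,
$$(t+2\lambda)\log e-C_1(G-\lambda\ell_\lambda)-C_2(t+2\lambda)$$
is a subsolution of the heat equation on $\{\varrho\le\Lambda\}\times[-2\lambda,0]$. Initially it is at most $C\lambda$. On $\{\varrho=\Lambda\}$ it is at most $C(\lambda)\Lambda^{\beta_0}-c\Lambda$. So for large $\Lambda$,
\begin{equation}\label{e:schwarz}
\omega\ge c\lambda\,\ddc\ell_\lambda\quad\text{on }P_\lambda .
\end{equation}

The same argument with $(t+2\lambda)\log\tr_\omega\bar\omega-C_1\lambda G$ gives $\omega\ge c(\lambda)\bar\omega$ on $P_\lambda$. Fixed cut-off functions therefore have bounded gradient and Laplacian, and $\square R\ge R^2/n$ gives a local lower bound for $R$. Thus $\varphi$ is locally semiconcave in $t$, so $\omega^n$ is locally bounded above. The metrics are now locally uniformly equivalent to $\bar\omega$.

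By the interior estimates of \cite{SW}, a subsequence of the $\varphi^\Lambda$ converges smoothly to a solution $\varphi$ on $X\times(-\infty,0]$. It satisfies \eqref{e:C0}--\eqref{e:schwarz}. By \eqref{e:schwarz}, a path from $\{\varrho=\lambda/2\}$ to $\{\varrho=\lambda\}$ has length at least $c\sqrt\lambda$ when $\lambda\ge|t|$. So the flow is complete. The convergence of the blow-downs follows from \eqref{e:C0} and Proposition \ref{p:compact}.

\subsection{Non-collapsing}
By \eqref{e:schwarz} there are time-independent cut-offs $\eta$, equal to $1$ on $\{\varrho\le\lambda/2\}$, with $|\nabla\eta|^2+|\Delta\eta|\le C/\lambda$ for $|t|\le\lambda$. These give $R\ge0$. Hence $\varphi$ is concave in $t$, and the rescaled metrics satisfy $\omega^n\le C\Omega$ on $P_1$. In particular the volume of $\{\varrho\le\lambda\}$ grows polynomially.

We use these cut-offs to justify Perelman's monotonicity \cite{Per}, as is done for shrinkers in \cite{LW}. Fix $t_0\le0$, $\tau_0>0$ and a rapidly decaying positive probability density $\nu(t_0)$. Let $\nu=(4\pi\tau)^{-n}e^{-\phi}$ be the minimal solution of the conjugate heat equation, where $\tau=\tau_0+t_0-t$. It is bounded and has mass one. Pairing it with the supersolution in \eqref{e:G} gives
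\begin{equation}\label{e:moment}
\int\varrho\,\nu(t)\le C(1+|t|)+C\int\varrho\,\nu(t_0).
\end{equation}
So $\int\nu|\log\nu|$ is locally bounded in $t$. The identity
$$\frac d{dt}\int\eta\,\nu\log\nu=\int\eta(|\nabla\phi|^2+R)\nu-\int\nu\log\nu\,\Delta\eta$$
then shows that $(|\nabla\phi|^2+R)\nu$ is integrable over compact time intervals.

Let $v$ be the integrand of $\mathcal W$, and let $\mathcal T=\mathrm{Ric}+\nabla^2\phi-g/2\tau$. Then
$$\frac d{dt}\int\eta^4v=\int2\tau|\mathcal T|^2\eta^4\nu-\int v\,\Delta\eta^4 .$$
We have $|v|\le C\nu(\tau|\mathcal T|+\tau|\nabla\phi|^2+\tau R+|\phi|+1)$ and $|\Delta\eta^4|\le C\eta^2/\lambda$. Absorb the term containing $|\mathcal T|$ and let $\lambda\to\infty$. This gives $\mathcal W(t)\le\mathcal W(t_0)$ for almost every $t<t_0$.

It remains to bound $\mathcal W(-\lambda)$ from below for large $\lambda$. Put $I=\lambda\int|\nabla\sqrt\nu|^2$. For $a,k\ge1$ let
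$$U=\{\lambda^n\nu>a,\ \varrho<k\lambda\}.$$
Rescale by $k\lambda$, so that $t=-1/k$ and $U$ has volume at most $1/a$. Let $\psi$ be given by Lemma \ref{l:weight} below on $\{\varrho\le2\}$, with $F=c\sqrt a\,1_U\,\omega^n/\Omega$. Extend it to $X$, unchanged on $\{\varrho\le1\}$, by taking the maximum with $\varphi_0+C\ell-C'$.

The function $B=|t|\psi-u(t)$ is bounded above on $X$ and bounded on $\{\varrho\le1\}$. It satisfies $\Delta B\ge ck^{-1}a^{1/2n}1_U-n$. Integration by parts gives
$$\int\nu e^B\Delta B\le\int e^B|\nabla\sqrt\nu|^2 .$$
Hence $U$ has $\nu$-measure at most $Ck^2(1+I)a^{-1/2n}$.

By \eqref{e:moment}, the set $\{\varrho\ge k\lambda\}$ has $\nu$-measure at most $C/k$ when $\lambda$ is large. Taking $k=a^{1/6n}$, we see that $\{\lambda^n\nu>a\}$ has measure at most $C(1+I)a^{-1/6n}$. Therefore
$$\mathcal W(-\lambda)\ge I-C\log(1+I)-C\ge-C.$$
The constant is independent of $t_0$, $\tau_0$ and $\nu(t_0)$. So $\mu(g(t_0),\tau_0)\ge-C$.

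\subsection{Uniqueness}
Let $\varphi$ be any solution with $\sup_{P_\lambda}|\varphi-\Psi_X|=o(\lambda)$. We first show that it converges at a polynomial rate.

Fix a compact neighborhood $\mathcal N$ of the identity in $\Aut(S,\xi)$. For $g\in\mathcal N$ let $\Psi_X^g$ be a model for $g^*\Psi$, with uniform H\"older bounds. Put
$$e(\lambda)=\lambda^{-1}\inf_{g\in\mathcal N,\ p\in\mathcal P'}\ \sup_{P_\lambda}|\varphi-\Psi_X^g-p| .$$
Then $e(\lambda)\to0$. Choose $(g_\lambda,p_\lambda)$ realizing the infimum up to an additive error $1$.

After increasing $\beta_0<1$, the following holds for $\epsilon\le1$. If $|\Psi^g_X-\Psi^{g'}_X+p|\le\epsilon\lambda$ on $P_\lambda$, then
\begin{equation}\label{e:sep}
\sup_{P_1\subset S}|g^*\Psi-g'^*\Psi|+\lambda^{-1}\sup_{P_\lambda}|p|\le C(\epsilon+\lambda^{\beta_0-1}).
\end{equation}
To see this, rescale and pass to $S$. Averaging over the torus generated by $\xi$ removes the non-constant part of $p$. Evaluating at $\varrho=t=0$ then bounds the constant part.

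Fix $\delta\in(0,1-\beta_0)$. We claim that for some $K$ and all large $\lambda$,
\begin{equation}\label{e:rate}
e(\lambda)\le\tfrac12\max_{2\le k\le K}e(k\lambda)+\lambda^{-\delta}.
\end{equation}
Suppose that this fails along $K,\lambda_i\to\infty$. Write $e_i,g_i,p_i$ for the data at $\lambda_i$. By \eqref{e:sep}, $g_i^*\Psi\to\Psi$. So a subsequential limit $g_\infty$ of the $g_i$ preserves $\Psi$. Replacing $g_i$ by $g_\infty^{-1}g_i$, we may assume that $g_i\to1$.

Let $\varphi_i'$ be the solution of Proposition \ref{p:local} for $g_i^*\Psi$ at scale $k_i\lambda_i$, where $k_i\to\infty$ slowly. Its error is $o(e_i\lambda_i)$, because $e_i>\lambda_i^{-\delta}$. Apply \eqref{e:sep} at consecutive scales, and recall that $g^*\Psi-g'^*\Psi$ is homogeneous of degree one. This shows that
$$w_i=(e_i\lambda_i)^{-1}(\varphi-\varphi_i'-p_i)$$
is bounded by $Ck(1+\log k)$ on the rescaled cylinder $P_k$. By Proposition \ref{p:liouville}, its limit has the form $\re H+\partial_r|_{r=0}\,\hat g_r^*\Psi$.

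Now replace $g_i$ by $\hat g_{e_i}g_i\in\mathcal N$, change $\varphi_i'$ accordingly, and absorb a lift of $\re H$ into $p_i$. By convexity in $r$, the quotients $(\hat g_{e_i}^*\Psi-\Psi)/e_i$ are bounded on each $P_k$. So the new $w_i$ are still bounded on each $P_k$, and their limit is zero. Proposition \ref{p:compact} gives $\sup_{P_1}|w_i|\to0$, which contradicts the definition of $e_i$. This proves \eqref{e:rate}.

Taking the supremum of \eqref{e:rate} over all scales beyond $\lambda$ gives $e(\lambda)\le2\lambda^{-\delta}$. By \eqref{e:sep}, both $g_\lambda^*\Psi$ and the coefficients of exponent one in $p_\lambda$ change by $O(\lambda^{-\delta})$ when $\lambda$ is doubled. They tend to $\Psi$ and $0$ respectively. Hence
$$E_\lambda(\varphi-\Psi_X)=O(\lambda^{1-\delta}).$$

Finally let $\varphi'$ be a second asymptotic solution, and take $\beta\in(\max\{b,1-\delta\},1)$. For large $\lambda_2$, the number $\sup_{\lambda\ge\lambda_2}\lambda^{-\beta}E_\lambda(\varphi-\varphi')$ is finite. By Lemma \ref{l:decay} it is at most half of itself, so it vanishes. Thus $\varphi-\varphi'$ is pluriharmonic, and the two flows coincide. This completes the proof of Theorem \ref{t:main}.

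\section{Local solutions}\label{s:local}

\subsection{Charts}
Each point of $S$ has a neighborhood in $\mathcal Z$ on which $mK_{\mathcal Z/\C^r}$ has an algebraic trivialization, and on which a linear projection gives a finite map $(\pr,\sigma)$ onto a product of balls in $\C^n\times\C^r$. In such a chart weights are functions, and the flow equation reads
$$\partial_tU=\log\big(q\,(\ddc U)^n/\pr^*dV\big).$$
Here $q=|J|^{2/m}$, where $J$ is a regular function cutting out the ramification divisor. So $q$ is H\"older, and it vanishes on the set $\Sigma$ of singular points of the fibers.

The fibers of the chart over $(y,\sigma)$ and $(y,0)$ are within distance $C|\sigma|^\gamma$ of each other. Let $Q(y,\sigma)$ be the discriminant of a general linear function on these fibers. Then $Q(\cdot,0)\not\equiv0$. Both $q$ and the distance between distinct sheets are at least $c|Q|^C$.

\begin{lemma}\label{l:Lp}
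After shrinking the chart, $\int q^{-\gamma}\Omega\le C$ on each fiber of $\sigma$, for some $\gamma>0$.
\end{lemma}

For one-parameter families this is in \cite{DGG}. The general case is proved in the Appendix. From now on we cover a given compact set $\{\varrho\le k\}$ by finitely many charts. We choose smooth functions $\zeta_a\le0$ which equal $-1$ near the boundary of the $a$-th chart, and whose zero sets still cover.

\begin{lemma}\label{l:weight}
Let $F\ge0$ satisfy $\int F^2\Omega\le C$ on $\{\varrho\le k\}\subset Z_\lambda$, with $\lambda$ large. Then in each chart there is a continuous psh function $v_a$ with $|v_a|\le C$ and $(\ddc v_a)^n\ge F\Omega$. Moreover there is a continuous weight $\psi$ on $-K$ over $\{\varrho\le k\}$ with
$$|\psi-\varphi_0|\le C,\qquad\ddc\psi\ge\tfrac12\chi,\qquad(\ddc\psi-\tfrac12\chi)^n\ge cF\Omega .$$
\end{lemma}

\begin{proof}
By Lemma \ref{l:Lp} and H\"older's inequality, the density of $\pr_*(F\Omega)$ is bounded in $L^p$ for some $p>1$. By \cite{Kol}, the Monge--Amp\`ere equation on the ball with this density and zero boundary values has a continuous solution, bounded in terms of the $L^p$ norm. Let $v_a$ be its pull-back. Then take $\psi=\varphi_0+\max_a(c_1v_a+c_2\zeta_a)$ with $0<c_1\ll c_2\ll1$.
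\end{proof}

Take $F=1$ and put $\Theta_0(t)=|t|\psi+\int_0^t(n\log|s|-C)\,ds$. This is a strict subsolution:
\begin{equation}\label{e:strict}
\partial_t\Theta_0\le\log(\ddc\Theta_0-\tfrac12|t|\chi)^n .
\end{equation}

\subsection{Transplanting weights}

\begin{lemma}\label{l:transplant}
Let $U(t)$ be a H\"older family of psh weights on $tK_S$ near $P_k$, with $\partial_tU\le\log\Omega+C$. Extend it to a H\"older family on $\mathcal Z$. For large $\lambda$ there is a family $U'(t)$ of psh weights on $P_k\subset Z_\lambda\times(-\infty,0]$, continuous apart from one downward jump, with
$$|U'-U|\le C\lambda^{-\gamma},\qquad\partial_tU'\le\log\Omega+C.$$
If $U$ solves the flow equation on $S^{\rm reg}$, then $U'$ can be taken to be a subsolution.
\end{lemma}

\begin{proof}
We first work in a chart. Let $\delta=C\lambda^{-\gamma}$ bound the distance between corresponding fibers of $\pr$ in $Z_\lambda$ and $S$. Put $r=\sqrt\delta$, and let $\alpha$ be the H\"older exponent of $U$. For $z\in Z_\lambda$, let $y_1,\dots,y_D$ be the points of $S$ over $\pr z$, with multiplicity. Define
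$$U_a(z,t)=\max_{i:\,|y_i-z|<r}\Big[U(y_i,t)+r^\alpha\sum_{j\ne i}\log(|z-y_j|^2+\delta^2)\Big].$$
Some $y_l$ is within $\delta$ of $z$. If $r/2\le|y_i-z|<r$, then the $i$-th term minus the $l$-th term is at most
$$Cr^\alpha-r^\alpha\log(r^2/8\delta^2)<0 .$$
So no term attains the maximum near the edge of its range. Hence $U_a$ is continuous, and off the discriminants it is locally a maximum of psh functions. Thus $U_a$ is psh, $\partial_tU_a\le C$ and $|U_a-U|\le C\lambda^{-\gamma}$.

Let $v_a$ be given by Lemma \ref{l:weight} with $F=q^{-\gamma}$. Fix $N$ large, and let $\epsilon$ be a sufficiently small power of $\lambda^{-1}$. Suppose that $U$ solves the equation. Where $q(z)\ge\epsilon^N$, we have $q(y_i)\le(1+\epsilon)q(z)$ for each admissible $i$. So there each term is a subsolution up to an error $\epsilon$. Where $q(z)<\epsilon^N$, we have $(\ddc\epsilon v_a)^n\ge\epsilon^{n-N\gamma}\Omega$, and this dominates the bound on $\partial_tU_a$. Therefore $U_a+\epsilon v_a-\epsilon t$ is a subsolution.

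For $t\le-\epsilon^{1/3}$ put
$$U'=(1-\epsilon^{1/3})\max_a\big(U_a+\epsilon v_a-\epsilon t+C\epsilon\zeta_a\big)+\epsilon^{1/3}\Theta_0 .$$
The terms $C\epsilon\zeta_a$ make the pieces glue. Their curvature is absorbed by the margin in \eqref{e:strict}.

The same formula, applied to $U(0)$ on the family $\mathcal Y$ and glued using $\epsilon^{1/2}|x|^2$, gives a psh function $U_0'$ on the base with $|U_0'-U(0)|\le C\lambda^{-\gamma}$. For $t>-\epsilon^{1/3}$ put $U'=U_0'+\Theta_0-C\lambda^{-\gamma}$, with constants chosen so that the jump is downward.
\end{proof}

We also need to compare $A$ with $L$. Since $L$ is big over $Y$, we have $C_0L-A\sim_{\mathbb R}E$ for some $C_0$ and some effective $E$. The function
$$\phi_\lambda=h+\log|s_E|^2-C_0\iota_\lambda^*\varphi_0$$
satisfies
\begin{equation}\label{e:E}
\ddc\phi_\lambda\ge2\bar\omega-C_0\iota_\lambda^*\chi .
\end{equation}
On $\{\varrho\le k\lambda\}\subset X$ it is at most $C\log\lambda$. Its mean over any $\bar\omega$-ball of radius $\lambda^{-C}$ in this set is at least $-C'\log\lambda$.

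\subsection{Proof of Proposition \ref{p:local}}
Let $\Lambda$ be large, and put $\epsilon=\Lambda^{-\kappa}$ and $T=\epsilon\Lambda$. Call a quantity \emph{negligible} if it is $O(\Lambda^{-\gamma})$ with $\gamma$ independent of $\kappa$. We take $\kappa>0$ so small that negligible quantities are much smaller than each of the finitely many powers of $\epsilon$ that occur below.

\emph{Step 1: construction.} Apply Lemma \ref{l:transplant} to $\Psi$ on $P_3$ at scale $\Lambda$, undo the rescaling, and add $h$. Extend the result to $X\times[-T,0]$ by taking its maximum with
$$h+|t|\varphi_0+(M-C_1(t+T))(\ell_{2\Lambda}-\log2)-C_2(t+T).$$
Here $C_1$, then $C_2$, then $M$ are large, depending on $\Lambda$. This expression is the smaller one on $\{\varrho\le\Lambda\}$ and the larger one near $\{\varrho=3\Lambda\}$. Call the result $\Theta$.

Write $\iota^*\Omega=\prod_i|s_i|^{2\alpha_i}d\bar V$, where the $s_i$ define the boundary divisors and $d\bar V$ is a smooth volume form on $\bar X$. Replace each $\log|s_i|^2$ by its regularized maximum with a very negative constant. This gives a smooth volume form $\bar\Omega=e^{\psi_+-\psi_-}d\bar V$, equal to $\Omega$ on $\{\varrho\le3\Lambda\}$. We have $\psi_\pm\le0$ and $\ddc\psi_\pm\ge-C\bar\omega$, with $C$ independent of $\Lambda$. By construction,
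$$\partial_t\Theta\le\log(\ddc\Theta-\bar\omega)^n+\log(\Omega/\bar\Omega).$$

Now solve
$$\partial_t\varphi=\log(\ddc\varphi)^n+\log(\Omega/\bar\Omega),$$
with $\varphi-h-|t|\varphi_0-M\ell$ smooth on $\bar X$. We take initial data with $\Theta\le\varphi\le\Theta+1$ at $t=-T$, given by Richberg's approximation. This is a parabolic Monge--Amp\`ere equation on $\bar X$ whose reference forms are K\"ahler, so it is solvable up to $t=0$ \cite{TZ}. It gives a solution in our sense on $\{\varrho\le3\Lambda\}$.

By \eqref{e:AM}, $\square(\varphi-\Theta)\ge\tr_\omega\bar\omega$. In particular $\varphi\ge\Theta$. The Schwarz lemma computation, with $\psi_+$ absorbed as in \cite{Paun}, gives
$$\square(\log\tr_\omega\bar\omega+\psi_+)\le C\tr_\omega\bar\omega .$$
For $t>-T$ the function $\varphi-\Theta$ tends to $+\infty$ at the boundary of $X$. The maximum principle therefore yields
\begin{equation}\label{e:apriori}
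(t+T)(\log\tr_\omega\bar\omega+\psi_+)\le CT(\varphi-\Theta).
\end{equation}

Let $u$ be the rescaling of $\varphi$ by $\Lambda$. On $\{\varrho\le1\}$, up to negligible errors, $u\ge\Psi$ for $t\in[-\epsilon,0]$, with equality at $t=-\epsilon$. We need an upper bound.

\emph{Step 2: a crude upper bound.} Let $U$ be a H\"older family. Suppose that $u\le U+e$ on $\{\varrho\le k\}$ at a time $t_1$, where $k\le1$ is fixed and $|t_1|$ is a power of $\epsilon$. We claim that
\begin{equation}\label{e:crude}
u\le U+e+C|t_1|^\gamma\quad\text{on }\{\varrho\le k/2\}\times[t_1,0].
\end{equation}
Let $\hat U$ be an ambient smoothing of $U(t_1)-|t_1|\varphi_0$ at scale $|t_1|$. Let $\zeta>0$ be a smooth defining function of $\{\varrho<k\}$. On this set the relevant background forms on $X$ are bounded by powers of $\Lambda$. So for large $C$,
$$\hat U+|t|\varphi_0+C(t-t_1)(\log\Lambda-\log\zeta)$$
is a supersolution of the rescaled equation. It is infinite on the lateral boundary, and \eqref{e:crude} follows by comparison.

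In particular $u\le\Psi+C\epsilon^\gamma$ on $\{\varrho\le\frac12\}$. Put $\theta=\epsilon^{\gamma/2}$ and $\Psi^+=D_{1+\theta}^*\Psi$. This again solves the flow on $S$. By \eqref{e:gap} and convexity,
$$\theta(c\varrho-C|t|)\le\Psi^+-\Psi\le C\theta(\varrho+|t|)\quad\text{on }S.$$
Hence $u\le\Psi^++C\theta\epsilon$ at the initial time and on the collar $\{\frac18\le\varrho\le\frac12\}$.

\emph{Step 3: comparison with $\Psi^+$.} Fix $N$ with $N\gamma\ge2$ in \eqref{e:crude}. Put
$$\hat u=u+\Lambda^{-1}\phi_\Lambda,\qquad W=(1-\epsilon^3)\hat u+\epsilon^3\Theta_0-\epsilon^2(t+\epsilon).$$
For $t\le-\epsilon^N$, \eqref{e:E} and \eqref{e:strict} show that $W$ is psh, so it descends to $Z_\Lambda$. They also give
\begin{equation}\label{e:W}
\partial_tW\le\log(\ddc W-c\epsilon^{N+3}\chi)^n-\epsilon^2 .
\end{equation}

Let $m_0$ be the maximum of $W-\Psi^+$ on $\{\varrho\le\frac12\}\times[-\epsilon,-\epsilon^N]$, attained at $(z_0,t_0)$. Suppose that it exceeds the maximum over the initial slice and the collar by at least $\epsilon^2$. Work in a small chart around $z_0$. Let $y(z)$ be a point of $S$ over $\pr z$ that is nearest to $z$, and put $\hat Q(z)=Q(\pr z,\sigma)Q(\pr z,0)$. Consider
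$$\Xi=W(z,t)-\Psi^+(y(z),t)-\epsilon^{N+4}|z-z_0|^2+\epsilon^{N+5}\log|\hat Q|^2 .$$

Take the ball of radius $\epsilon^{N'}$ about $\pr z_0$, and the component of its preimage containing $z_0$. For $N'$ large, $\Psi^+$ varies by less than $\epsilon^{N+5}$ on this component. The maximum of $W(\cdot,t_0)$ over its sheets is psh on the ball. The mean of $\log|\hat Q|^2$ over the ball is at least $-C|\log\epsilon|$. So the sub-mean value inequality gives
$$\sup\Xi\ge m_0-C\epsilon^{N+5}|\log\epsilon| .$$

It follows that $\Xi$ approaches its supremum only in the interior of the chart, after the initial time, and where $|\hat Q|\ge\epsilon^C$. The exponent $C$ does not depend on $\kappa$. In that region $y(z)$ is a local biholomorphism into $S^{\rm reg}$, and $q(y(z))/q(z)-1$ is negligible. So $\Xi$ attains its maximum there. At the maximum, \eqref{e:W} gives
$$\partial_t\Psi^+\le\log(\ddc\Psi^+)^n-\tfrac12\epsilon^2,$$
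which is a contradiction.

Thus $\hat u\le\Psi^++C\theta\epsilon$. The same bound holds for $u$ on $\{\varrho\le\frac14\}$, by the sub-mean value inequality on $\bar\omega$-balls of radius $\Lambda^{-C}$ and the lower bound for the mean of $\phi_\Lambda$. By \eqref{e:crude} with $t_1=-\epsilon^N$, it persists up to $t=0$ on $\{\varrho\le\frac18\}$.

We conclude that $|u-\Psi|\le C\theta\epsilon$ on $P_{\epsilon/2}$. With $\lambda=T/2$, this says that $|\varphi-\Psi_X|\le C\theta\lambda$ on $P_\lambda$, and $\theta$ is a negative power of $\lambda$. The bound on $\tr_\omega\bar\omega$ follows from \eqref{e:apriori}, since $\psi_+\ge-C\log\lambda$ on $P_\lambda$. All constants depend on the shrinker only through the bounds in Section \ref{s:setup}, which gives the uniformity in $g$. \qed

\section{The linearized equation}\label{s:linear}

\subsection{Proof of Proposition \ref{p:compact}}
Near a point of $S^{\rm reg}$ the family $\mathcal Z$ is a holomorphic product, and $\iota_\lambda$ is an isomorphism. On a coordinate ball, $\bar\omega$ has mass $O(\log\lambda)$ by \eqref{e:E}, and its density is at most $\lambda^C$. So it has a potential of size $O(\log^2\lambda)$. Hence the rescaled metrics have local potentials which solve the flow equation and converge uniformly to $\Psi$.

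A solution which is $C^0$-close to a smooth non-degenerate solution is smoothly close to it in the interior. This is the parabolic form \cite{Wang} of Savin's small perturbation theorem, and it gives the smooth convergence. The $w_i$ solve linear parabolic equations whose coefficients converge. So a subsequence converges to a solution of $\square w=0$.

Assume now that $w=0$. By symmetry it suffices to bound $w_i$ from above. Let $u$ be the rescaling of $\varphi_i'$ and let $\square$ be its heat operator. Then $\square w_i\le0$ by concavity. We construct a barrier.

For a constant $c_0$ put
$$U(t)=\inf_{1/2\le\mu\le1}\big(D_\mu^*\Psi(t)-c_0\log\mu\big).$$
This is psh by Kiselman's minimum principle \cite{Kis}. It is H\"older, it satisfies $\partial_tU\le\log\Omega+C$, and $U\le\Psi$. By convexity, $U=\Psi$ on $P_2$ when $c_0$ is large. By \eqref{e:gap}, there is $k$ such that $U\le\Psi-1$ on $\{\varrho=k\}\times[-2,0]$. Let $U'$ be its transplant from Lemma \ref{l:transplant}.

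Let $\psi$ be given by Lemma \ref{l:weight} with $F=\min\{1,\mathrm{dist}(\cdot,\Sigma)\}^{-\gamma}$. This is allowed by Lemma \ref{l:Lp}. For $\epsilon>0$ put
$$B=u-(1-\epsilon)U'-\epsilon|t|\psi+\zeta(t).$$
By \eqref{e:AM},
$$\square B\ge n\log(\epsilon|t|)+\log F-C+\zeta'(t).$$
Choose $\zeta\ge0$ with $\zeta(-2)=1$, $\zeta=0$ on $[-1,-\delta]$, and $\zeta'=C-n\log(\epsilon|t|)$ on $[-\delta,0]$. Take $\delta$ so small that $\zeta(0)\le\epsilon$.

Then $\square B\ge0$ on $\{\varrho\le k\}\times[-2,0]$, except on a set where $t\le-\delta$ and $F$ is bounded. On that set $w_i\to0$ uniformly. For large $i$ we have $B\ge-C\epsilon$ everywhere, $B\le C\epsilon$ on $P_1$, and $B\ge\frac12$ on the parabolic boundary.

If $|w_i|\le M$ on the cylinder, the maximum principle for $w_i-2MB$ gives $\limsup_i\sup_{P_1}w_i\le CM\epsilon$. Now let $\epsilon\to0$. \qed

\subsection{Proof of Proposition \ref{p:liouville}}
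Integrals are taken against $e^{-\varphi_S}=e^{-f}\omega_S^n$. The operator $\Delta_f=\Delta-\mathcal L$ is symmetric for this measure. With $\lambda=e^{-s}$, the function $v_s=\lambda^{-1}D_\lambda^*w(-\lambda)$ solves
$$\partial_sv=\Delta_fv+v .$$

The potential of $\omega_S$ is locally bounded, so the singular set has zero capacity. Together with $f\ge c\varrho-C$, this gives cut-offs $\eta_j\to1$, compactly supported in $S^{\rm reg}$, with
$$\int(1+\varrho)^N|\partial\eta_j|^2\to0\qquad\text{for any given }N.$$
By the Caccioppoli inequality, $v$ is therefore given by the semigroup of the Friedrichs extension of $\Delta_f$. We have $\|v_s\|_{L^2}\le C(1+|s|)$ for $s\le0$. So the spectral measure of $v_s$ for $-\Delta_f$ is supported in $[0,1]$. Under the stronger growth assumption it is supported in $[0,\beta]$.

Let $\mathcal O$ be the space of $L^2$ holomorphic functions. It is spanned by the homogeneous regular functions. One of exponent $a$ is an eigenfunction of $-\Delta_f$ with eigenvalue $a$. Apply the H\"ormander--Demailly estimate \cite[Chapter VIII]{Dem} to $-K_S$-valued $(n,0)$-forms on an affine open subset of $S^{\rm reg}$. It gives
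\begin{equation}\label{e:Hor}
\inf_{H\in\mathcal O}\int|v-H|^2e^{-\varphi_S}\le\int|\bar\partial v|^2e^{-\varphi_S}.
\end{equation}
So $-\Delta_f\ge1$ on real functions orthogonal to $\mathcal O$. This proves the last assertion of the proposition. In general it shows that $w-\re H$ corresponds to a real function $v\perp\mathcal O$ with $\Delta_fv=-v$. This $v$ gives equality in \eqref{e:Hor}.

Varying $v$ by complex test functions shows that $V=\nabla^{1,0}v$ has divergence $-v$ with respect to $e^{-\varphi_S}$. The imaginary part of this equation says that $\xi v=0$.

Inequality \eqref{e:Hor} also holds for the weight $\varphi_S+\epsilon\phi$ and its metric, where $\phi\in C_c^\infty(S^{\rm reg})$ and $|\epsilon|$ is small. Differentiate at $\epsilon=0$ and integrate by parts twice. This gives
$$0=\int\big(\phi_{i\bar j}V^i\bar V^j+\phi(|V|^2-v^2)\big)=\int\phi\,|\bar\partial V|^2 .$$
Thus $V$ is holomorphic, and it extends to $S$.

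The field $V$ commutes with $\xi$, so it preserves the finite dimensional weight spaces of the anticanonical ring. It therefore integrates to automorphisms. Let $g_r$ be the flow of $\re V$. The divergence identity says that $\partial_r|_{r=0}\,g_r^*\varphi_S=v$, and that $\operatorname{Im}V$ preserves $\varphi_S$. The latter implies that $g_r^*\Psi$ is convex in $r$. \qed

\section{Examples and a question}\label{s:ex}

\begin{proposition}\label{p:tame}
The following are tame:
\begin{enumerate}
\item all smooth complete K\"ahler-Ricci shrinkers;
\item compact shrinkers with H\"older continuous potential, such as compact orbifold shrinkers;
\item Ricci-flat K\"ahler cones with locally H\"older continuous potential, such as those with orbifold link;
\item products of tame shrinkers, and their quotients by finite groups of symmetries acting freely in codimension one.
\end{enumerate}
\end{proposition}

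\begin{proof}
In (2), $\Psi$ is H\"older up to $t=0$ by homogeneity. The average of two time translates of $\Psi$ is a subsolution. Comparing it with $\Psi$ from an initial time $t_1\to-\infty$, where the two differ by $o(1)$ since $\partial_t\Psi$ is continuous, shows that $\Psi$ is concave in $t$. Here $f$ is continuous because $\mathcal L\varphi_S$ is, which we include in the hypothesis of (2); it is automatic for orbifolds. So $R\ge0$. Item (3) is immediate. Item (4) follows from the descent of H\"older functions in Section \ref{s:setup}.

For (1), $S$ is a polarized Fano fibration by \cite{SZ} and $f$ is proper. We have $R\ge0$, and $R\le C$ by Li--Zhang \cite{LZ}. Hence $|\partial_t^2\Psi|\le C/|t|$, so $\Psi$ is H\"older in time up to $t=0$. The soliton identity $\mathcal Lf=f+n-R$ shows that
$$\Psi(0)=\lim_{\lambda\to\infty}\lambda^{-1}D_\lambda^*f=f+O(1).$$
Thus $\Psi(0)$ is proper and homogeneous, hence positive on $\{\varrho>0\}$.

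The function $v=\varphi_S-\varphi_0-\Psi(0)$ satisfies $\mathcal Lv=O(1)$, so $v=O(\log(2+\varrho))$. Also $\Delta v\le n-\tr_{\omega_S}\chi$. The Schwarz lemma computation gives
$$\Delta_f\log\tr_{\omega_S}\chi\ge-C\tr_{\omega_S}\chi-C .$$
So for suitable constants, $B=\log\tr_{\omega_S}\chi-C_1v-C_2\log(f+C_3)$ satisfies $\Delta_fB\ge ce^B-C$. The maximum principle with cut-offs in $f$ bounds $B$ from above.

Therefore $\tr_{\omega_S}\chi\le C(1+\varrho)^C$. By self-similarity, $\ddc\Psi(t)\ge c|t|^C\chi$ on compact sets. The volume form is locally bounded above, so $\ddc\Psi(t)\le C|t|^{-C}\chi$. Interpolating with the H\"older bound in time shows that $\Psi$ is H\"older.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:CY}]
The homogeneous generator of $-mK_S$ lifts to a nowhere vanishing homogeneous section on $\mathcal Z$. It defines a fiberwise volume form $\Omega_0$ with zero Ricci form, and we may take $\Psi(t)=\Psi(0)+t\log\Omega_0$. If $\varphi$ is the asymptotic solution, then so is $\varphi(t-s)+s\log\Omega_0$ for every $s>0$. By uniqueness the flow is static, hence Ricci-flat. The bound on $\mu$ gives Euclidean volume growth.
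\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Hilb}]
A crepant resolution of $S$ has the same anticanonical ring as $S$. The grading by $\xi$ defines the required negative valuation, and Theorem \ref{t:main} applies. If $M$ is a shrinker surface, then $\mathrm{Sym}^kM$ is tame by Proposition \ref{p:tame}, and $\mathrm{Hilb}^kM\to\mathrm{Sym}^kM$ is a projective crepant resolution.
\end{proof}

H\"older estimates for singular K\"ahler metrics are known under geometric hypotheses \cite{GSS}. This suggests the following.

\begin{question}
Is every singular K\"ahler-Ricci shrinker in the sense of \cite{SZ} tame?
\end{question}

\appendix
\section{Proof of Lemma \ref{l:Lp}}
Choose $\gamma$ so small that $(S,\mathcal D)$ is klt on the chart, where $\mathcal D=\frac\gamma m\operatorname{div}J$. The same then holds for nearby fibers.

By weak toroidalization \cite{ADK}, there are smooth modifications $B'$ of $\C^r$ and $\mathcal Z'$ of $\mathcal Z$ such that $\mathcal Z'\to B'$ is toroidal. The boundary of $\mathcal Z'$ contains the exceptional locus and the preimages of $\Sigma$ and $\mathcal D$.

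Let $\mathcal B$ be the pull-back of the boundary of $B'$ to $\mathcal Z\times_{\C^r}B'$. By inversion of adjunction, the pair given by $\mathcal D+\mathcal B$ is dlt over the chart. Its lc centers are the preimages of the strata of $B'$. The family is generically smooth along these, so an lc place is determined by its restriction to $B'$.

Cover the preimage of a compact part of the chart by finitely many toric charts. In each, the volume form $q^{-\gamma}\Omega$ is comparable to the squared modulus of a monomial times the relative logarithmic volume form. The monomial defines a linear function $a$ on the cone $\Gamma$ of the chart, namely the log discrepancy of the pair above. So $a\ge0$, and the face $\{a=0\}$ maps injectively to the cone of $B'$.

In logarithmic coordinates, the integral over a general fiber is therefore at most $C\int_\Pi e^{-2a}$, where $\Pi$ is a fiber of the map of cones. On $\Gamma$ we have $a\ge c\,\mathrm{dist}(\cdot,\{a=0\})$. By injectivity, $\Pi\cap\{a\le s\}$ has diameter at most $Cs$, uniformly in $\Pi$. Hence these integrals are uniformly bounded. The bound extends to all fibers by Fatou's lemma. \qed

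\end{document}
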